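\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fz}{\mathfrak{z}}
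\newcommand{\bs}{\backslash}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\sgn}{sgn}

\title[The Lee--Szczarba map of an arithmetic group]{Image and kernel of the Lee--Szczarba map of an arithmetic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be an arithmetic subgroup of a reductive group over $\Q$. The Lee--Szczarba map goes from the top-degree rational cohomology of $\Gamma$ to the top homology of the Tits building modulo $\Gamma$. We show that this map is always surjective, and that its kernel is spanned by classes coming from the first homology of Levi subgroups of rank one. The group need not be split, and $\Gamma$ need not be a congruence subgroup. It follows that the map is an isomorphism unless one of the rank-one subgroups is locally $\mathrm{SO}(n,1)$ or $\mathrm{SU}(n,1)$. Outside these cases, the top Betti number of $\Gamma$ is an alternating sum of numbers of conjugacy classes of parabolic subgroups.
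\end{abstract}

\maketitle

\section{Introduction}

Let $\bG$ be a connected reductive group over $\Q$ of semisimple $\Q$-rank $r\geq 1$. Groups over number fields are included by restriction of scalars. The \emph{Tits building} $\cB$ of $\bG$ is an $(r-1)$-dimensional complex whose simplices correspond to the proper parabolic $\Q$-subgroups. Its only non-zero reduced rational homology group is the \emph{Steinberg module} $\St=\tilde H_{r-1}(\cB;\Q)$.

Let $\Gamma\subset\bG(\Q)$ be an arithmetic subgroup of virtual cohomological dimension $\nu$. Borel--Serre duality \cite{BS} identifies its top-degree cohomology with the coinvariants of the Steinberg module,
\[
H^{\nu}(\Gamma;\Q^{\chi})\cong \St_\Gamma .
\]
Here $\chi$ is the orientation character of the action on the symmetric space, see \cite{PS}. It is trivial if $\bG(\R)$ is connected, for instance if $\bG$ is semisimple and simply connected. The projection $\pi\colon\cB\to\Gamma\bs\cB$ onto the finite quotient complex induces the \emph{Lee--Szczarba map}
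\[
\pi_*\colon \St_\Gamma\longrightarrow \tilde H_{r-1}(\Gamma\bs\cB;\Q).
\]
We are interested in how far this map is from being an isomorphism.

For the principal congruence subgroup of prime level $p$ in $\SL_n(\Z)$, Lee--Szczarba \cite{LS} conjectured that $\pi_*$ is an isomorphism and proved this for $p=3$. Miller--Patzt--Putman \cite{MPP} showed that for these groups it is always surjective, but injective only for $p\leq 5$. Church--Farb--Putman \cite{CFP} proved surjectivity for the general linear group of a number ring. Further families are discussed in Section~\ref{sec_relation}.

We determine the image and the kernel for all arithmetic groups. There is one evident source of elements in the kernel. A wall cuts an apartment of $\cB$ into two halves. Let $\fh$ be the part of the fundamental cycle of the apartment that is supported on one of them. If $\gamma\in\Gamma$ fixes the wall pointwise, then
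\[
\gamma\fh-\fh
\]
is a cycle, and $\pi$ sends it to zero. We call it a \emph{folded class}. For $r=1$, the wall is empty and $\fh$ is a single vertex up to sign.

\begin{theorem}\label{thm_main}
For every arithmetic subgroup $\Gamma\subset\bG(\Q)$, the map $\pi_*$ is surjective and its kernel is spanned by the images of the folded classes.
\end{theorem}

The next result computes the target of $\pi_*$.

\begin{theorem}\label{thm_spherical}
For every arithmetic subgroup $\Gamma\subset\bG(\Q)$ and all $i<r-1$, we have $\tilde H_i(\Gamma\bs\cB;\Q)=0$.
\end{theorem}

\subsection{Top Betti numbers}
Let $\Delta$ be a set of simple $\Q$-roots. For $I\subseteq\Delta$, let $h_I(\Gamma)$ be the number of $\Gamma$-conjugacy classes of parabolic $\Q$-subgroups of type $I$. The minimal parabolic subgroups have type $\emptyset$, and $h_\Delta(\Gamma)=1$. For $\alpha\in\Delta$, let $\bH_\alpha$ be the subgroup generated by the root groups of $\alpha$ and $-\alpha$. It is almost $\Q$-simple of $\Q$-rank one.

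\begin{corollary}\label{cor_betti}
For every arithmetic subgroup $\Gamma\subset\bG(\Q)$,
\[
\dim H^\nu(\Gamma;\Q^\chi)\geq\sum_{I\subseteq\Delta}(-1)^{|I|}h_I(\Gamma).
\]
If no $\bH_\alpha(\R)$ is locally isomorphic to a group $\mathrm{SO}(n,1)$ or $\mathrm{SU}(n,1)$, then $\pi_*$ is an isomorphism and equality holds.
\end{corollary}

By \cite{MPP}, the hypothesis cannot be dropped. It holds for every isotropic group over a number field with at least two archimedean places, so in particular for all isotropic orthogonal and unitary groups over such fields. It also holds for $\SL_n(D)$, where $D$ is any finite-dimensional division algebra over $\Q$ other than $\Q$, an imaginary quadratic field or a definite quaternion algebra with centre $\Q$. Here is an example in which the sum can be evaluated.

\begin{corollary}\label{cor_quaternion}
Let $k$ be a totally real field of narrow class number one. Let $\cO$ be a maximal order of class number $h$ in a totally definite quaternion algebra over $k$. Define
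\[
a_0=1,\qquad a_1=h,\qquad a_n=(h-1)(a_{n-1}+a_{n-2}).
\]
Then $\dim H^\nu(\GL_n(\cO);\Q)\geq a_n$ for all $n\geq2$, with equality if $k\neq\Q$.
\end{corollary}

For $h=2$ one obtains the Fibonacci numbers $3,5,8,\dots$. This happens for the algebra over $\Q(\sqrt{29})$ that is ramified only at the two real places.

\subsection{Proof sketch for Theorem~\ref{thm_main}}
Let $\bM$ be the centraliser of a maximal split torus. A $\Gamma$-invariant function on chambers or on apartments can be viewed as an adelic function that is left-invariant under $\bM(\Q)$. We decompose it according to the irreducible representations $\sigma$ occurring in the algebraic modular forms on $\bM$. Each $\sigma$ divides the roots $\beta$ into two kinds, according to whether or not it is trivial on the part of $\bM$ generated by the root groups of $\pm\beta$.

If $\sigma$ is non-trivial there, a non-zero function of type $\sigma$ cannot be invariant under both root groups. Hence a vanishing sum over the chambers of an apartment breaks into two vanishing sums along the wall of $\beta$. The remaining roots are handled by averaging over $p$-adic flag varieties. This gives surjectivity.

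For the kernel, we take an invariant functional on $\St$ that vanishes on folded classes. For each wall separately, its value on an apartment is a sum of contributions of the two halves. The difficulty is to cut along many walls at once. We realise each cut by an operator at an auxiliary prime, with a different prime for each wall, so that the cuts commute. The resulting pieces are again treated by averaging.

\subsection{Relation to earlier work}\label{sec_relation}
Top-degree cohomology of principal congruence subgroups has been studied by Pal \cite{Pal} for $\SL_n$ over Euclidean number rings, by Scalamandre \cite{Sca} for $\SL_n$ over general number rings, and by Capovilla-Searle \cite{Cap} for $\mathrm{Sp}_{2n}(\Z)$. Miller--Pal--Patzt \cite{MPaP} gave lower bounds for symplectic groups, and Schwermer \cite{Sch} constructed top-degree classes for $\SL_n$ over $\Q$ using Eisenstein series. For Chevalley groups over Euclidean number rings, the top-degree cohomology vanishes by Br\"uck--Santos Rego--Sroka \cite{BSS} and Gentili \cite{Gen}. These works concern congruence subgroups of groups that are split over their field of definition. We are not aware of an earlier description of the image or kernel of $\pi_*$ for general $\bG$ and $\Gamma$.

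Our proof uses neither a Euclidean algorithm nor Eisenstein series. Its deepest input is that the congruence kernel is finite and central in rank at least two, which lets us include non-congruence subgroups. Two of the techniques have well-known precedents. Averaging a cone in a building over its apex goes back to Gromov, see \cite{LMM}; here the average takes the form of a standard intertwining integral. The argument in Lemma~\ref{lem_symbol} that rank-one relations suffice to define the Steinberg module is that of Steinberg \cite{Ste}.

\subsection{Outline}
Section~\ref{sec_basics} sets up the adelic language and the averaging operator. Section~\ref{sec_cochains} treats invariant cochains on the building, and Section~\ref{sec_kernel} treats the kernel of $\pi_*$. The results stated above are deduced in Section~\ref{sec_proofs}. Section~\ref{sec_questions} lists open questions.

\section{Basics}\label{sec_basics}

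In Sections~\ref{sec_basics}--\ref{sec_kernel}, we assume that $\bG$ is simply connected and almost $\Q$-simple with $r\geq2$. In these sections, chains and cochains have complex coefficients.

\subsection{Roots and apartments}
We refer to \cite{BT} for the structure theory. Let $\bT$ be a maximal $\Q$-split torus, with centraliser $\bM$, root system $R$ and Weyl group $W$. The system $R$ need not be reduced. For $\beta\in R$, let $\fg_\beta$ be the root space. Let $\bU_\beta$ be the unipotent group whose Lie algebra is the sum of the root spaces on the ray through $\beta$. Let $\bL_\beta$ be generated by $\bM$ and $\bU_{\pm\beta}$.

The torus $\bT$ determines an apartment $\Sigma$. The group $\bL_\beta(\Q)$ is the pointwise stabiliser of the wall $\beta=0$, and $\bM(\Q)\bU_\beta(\Q)$ fixes the half $\beta\geq0$ pointwise.

A base $\Delta\subset R$ determines a chamber $c_0$ of $\Sigma$ with stabiliser $\bP=\bM\bN$. For $J\subseteq\Delta$, we write $\bP_J=\bL_J\bN^J$ for the standard parabolic subgroup, $R_J$ and $W_J$ for the roots and Weyl group of $\bL_J$, and $\bN_J=\bN\cap\bL_J$. A bar denotes the opposite unipotent group. The fundamental cycle of $\Sigma$ is
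\[
[\Sigma]=\sum_{w\in W}\sgn(w)\,w^{-1}c_0 .
\]

For opposite chambers $c,b$, let $[c,b]$ be the fundamental cycle of the apartment containing them, normalised to have coefficient $1$ at $c$. The Solomon--Tits theorem \cite{Sol} says that, for fixed $b$, the cycles $[c,b]$ form a basis of $\St$. Thus every top-dimensional cycle $z$, with coefficients $z(c)$, satisfies
\begin{equation}\label{eq_ST}
z=\sum_{c\text{ opposite }b}z(c)\,[c,b].
\end{equation}
The same holds in the building of $\bL_J$.

We also need the following standard fact.

\begin{lemma}\label{lem_bracket}
If $\beta$, $\gamma$ and $\beta+\gamma$ are roots, then $[\fg_\beta,\fg_\gamma]=\fg_{\beta+\gamma}$.
\end{lemma}
\begin{proof}
After exchanging $\beta$ and $\gamma$, we may assume $\langle\beta+\gamma,\beta^\vee\rangle>0$. A non-zero $X\in\fg_\beta$ lies in a rational $\mathfrak{sl}_2$-triple $(X,H,Y)$ with $Y\in\fg_{-\beta}$. The element $H$ is the derivative of a rational cocharacter of $\bM$, hence of $\bT$. It is orthogonal to $\ker\beta$ for the Killing form and has $\beta(H)=2$, so it is the coroot $\beta^\vee$. In a finite-dimensional $\mathfrak{sl}_2$-module, all vectors of positive weight lie in the image of $X$.
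\end{proof}

\subsection{The arithmetic completion}\label{sec_completion}
Let $G$ be the completion of $\bG(\Q)$ with respect to its arithmetic subgroups. By strong approximation and the work of Raghunathan on the congruence subgroup problem in rank at least two \cite{Rag1,Rag2}, see also \cite{PR}, there is a central extension
\[
1\longrightarrow C\longrightarrow G\longrightarrow\bG(\Af)\longrightarrow1
\]
with $C$ finite. Fix a compact open subgroup $K\subset G$ that maps isomorphically onto a product $\prod_p\bar K_p$. We write $K=\prod_pK_p$ accordingly. Until the end of Section~\ref{sec_kernel}, we take
\[
\Gamma=\bG(\Q)\cap K .
\]
Every arithmetic subgroup contains one of this form. We have $\bG(\Q)/\Gamma=G/K$, and we identify functions on these two sets. Groups act on functions by $(g\cdot F)(x)=F(g^{-1}x)$. When we call a function on $G$ or on a subgroup of $G$ invariant, we mean invariant under this action. The stabiliser of a locally constant function is closed.

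The letter $S$ always denotes a finite non-empty set of primes. Let $G_S$ be the preimage in $G$ of $\bG(\Q_S)=\prod_{p\in S}\bG(\Q_p)$, and write $K=K_S\times K^S$. Each $\bG(\Q_p)$ is generated by unipotent elements and is perfect \cite[Section 7.2]{PlR}. Since $C$ is abelian, $G_S$ therefore commutes with all elements of $G$ whose image is trivial at $S$.

Let $M$, $M_S$ and $L_{\beta,p}$ be the preimages of $\bM(\Af)$, $\bM(\Q_S)$ and $\bL_\beta(\Q_p)$. For unipotent groups we use lifts instead of preimages. If $\bU$ is a unipotent $\Q$-subgroup and $u\in\bU(\Af)$, take the unique $|C|$-th root of $u$ in $\bU(\Af)$, lift it to $G$, and raise the lift to the power $|C|$. The resulting section is continuous and compatible with conjugation. On the dense subgroup $\bU(\Q)$ it is the inclusion, so it is a homomorphism. We denote the images of $\bU(\Af)$ and $\bU(\Q_S)$ by $U$ and $U_S$. In particular, $U$ is the closure of $\bU(\Q)$ in $G$.

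We call a prime $p$ \emph{good} if the following hold for all roots $\beta$ and all bases.
\begin{itemize}
\item For $\bU\in\{\bN,\bU_\beta\}$, we have $\bar K_p\cap\bM\bU=(\bar K_p\cap\bM)(\bar K_p\cap\bU)$, and the lift of $\bar K_p\cap\bU$ lies in $K_p$.
\item We have $L_{\beta,p}=U_{-\beta,p}M_p(K_p\cap L_{\beta,p})$, and $K_p\cap L_{\beta,p}$ contains a representative of the reflection in $\beta$.
\end{itemize}
Spreading out these finitely many groups over some $\Z[1/n]$ shows that almost all primes are good.

Put $H_{J,S}=\langle N_{J,S},\bar N_{J,S}\rangle$. Let $E_J\subset H_{J,S}$ be generated by the $S$-components of the elements of $\bN_J(\Q)$ and $\bar\bN_J(\Q)$. We define $H_{\beta,S}$ and $E_\beta$ in the same way from $\bU_{\pm\beta}$; this is the case $|J|=1$ for a suitable base. The group $H_{\beta,p}$ is normalised by $M$. It is open and of finite index in the preimage of the $\Q_p$-points of the semisimple group generated by $\bU_{\pm\beta}$. The $\Q_p$-points of a reductive group are compactly generated \cite[Section 13]{BT}, so $M\cap H_{\beta,p}$ is a compactly generated normal subgroup of $M$.

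\begin{lemma}\label{lem_dense}
The group $E_J$ is dense in $H_{J,S}$, and $M\cap E_J$ is dense in $M\cap H_{J,S}$.
\end{lemma}
\begin{proof}
The first claim is weak approximation for unipotent groups. Suppose that $e\in E_J$ is close to $m\in M\cap H_{J,S}$. The image of $e$ is a rational point of the open cell $\bar\bN_J\bM\bN_J$. Its unipotent factors $\bar n$ and $n$ are rational and $S$-adically close to $1$. Then $\bar n^{-1}en^{-1}\in M\cap E_J$ is close to $m$.
\end{proof}

\subsection{Algebraic modular forms}\label{sec_forms}
Let $\cV$ be the space of functions on $\bM(\Q)\bs M$ that are right-invariant under some open subgroup. These are algebraic modular forms in the sense of Gross \cite{Gro}. The group $M$ acts on $\cV$ by right translation. By finiteness of class numbers, each compact open subgroup has a finite-dimensional space of fixed vectors. Since $\bM/\bT$ is anisotropic, the space $\bT(\R)^0\bM(\Q)\bs(\bM(\R)\times M)$ is compact and has an invariant probability measure \cite[Chapter 5]{PlR}. This gives an invariant inner product on $\cV$. We can therefore fix an orthogonal decomposition
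\[
\cV=\bigoplus\sigma
\]
into irreducible subrepresentations. For a summand $\sigma$, put
\[
\Psi=\Psi_\sigma=\{\beta\in R\mid M\cap H_{\beta,p}\text{ acts trivially on $\sigma$ for all }p\}.
\]

\begin{lemma}\label{lem_psi}
Let $\beta\in R$.
\begin{enumerate}
\item If $\beta\notin\Psi$, then $\sigma^{M\cap H_{\beta,\ell}}=0$ for infinitely many primes $\ell$.
\item If $\beta\in\Psi$ and $s\in\langle U_\beta,U_{-\beta}\rangle$ normalises $M$, then $\sigma(s^{-1}ms)=\sigma(m)$ for all $m\in M$. In particular, the reflection in $\beta$ preserves $\Psi$.
\end{enumerate}
\end{lemma}
\begin{proof}
We begin with an observation. Let $e\in M$ be a word in $U_\beta$ and $U_{-\beta}$, and let $v\in\sigma$. For a large finite set $S'$, the element $e$ is the product of its components $e_p\in M\cap H_{\beta,p}$, for $p\in S'$, and an element of $M\cap K^{S'}$ that fixes $v$. So $e$ acts trivially on $\sigma$ if all $e_p$ do. Taking $e=m^{-1}s^{-1}ms$ proves (2).

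For (1), note that a normal subgroup of $M$ either acts trivially on $\sigma$ or has no non-zero fixed vector. Suppose that $M\cap H_{\beta,\ell}$ acts trivially for all $\ell$ outside a finite set $S$. Any $e\in M\cap E_\beta$ is the $S$-component of a word $\mu$ in $\bU_{\pm\beta}(\Q)$, and $\mu\in\bM(\Q)$. By the observation, $e^{-1}\mu$ acts trivially on $\sigma$. Hence $v(e)=v(\mu)=v(1)$ for all $v\in\sigma$. By Lemma~\ref{lem_dense}, this extends to all $e\in M\cap H_{\beta,S}$. Applying it to the translates of $v$ gives $v(em)=v(m)$ for all $m\in M$. As $M\cap H_{\beta,S}$ is normal in $M$, it acts trivially on $\sigma$. So $\beta\in\Psi$.
\end{proof}

Let $F$ be a function on $\bM(\Q)\bs G/K$. For $g\in G$, the function $m\mapsto F(mg)$ lies in $\cV$. We write $F^\sigma(g)$ for its component in $\sigma$. Then
\begin{equation}\label{eq_components}
F^\sigma(mg)=\sigma(m)F^\sigma(g),\qquad F(g)=\sum_\sigma F^\sigma(g)(1),
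\end{equation}
and the sum is finite for each $g$. If $F$ is bounded, so is $F^\sigma$. If $F$ is invariant under a subgroup normalised by $M$, so is $F^\sigma$. The restriction of $F^\sigma$ to $G_S$ belongs to the space
\[
\cF_S=\{F\colon G_S\to\sigma^{M\cap K^S}\mid F(mxk)=\sigma(m)F(x)\text{ for }m\in M_S,\ k\in K_S\}.
\]

The next lemma takes us back from $\cF_S$ to the building. Put $\Lambda=\bG(\Q)\cap G_SK^S$, and write $\lambda\in\Lambda$ as $\lambda_Sk$ with $\lambda_S\in G_S$ and $k\in K^S$. Any finite subset of $\bG(\Q)$ lies in $\Lambda$ once $S$ is large enough.

\begin{lemma}\label{lem_dictionary}
For all sufficiently large $S$, the group $\Lambda$ is transitive on chambers and the following holds. If $F\in\cF_S$ is $N_S$-invariant, then
\[
f(\lambda^{-1}c_0)=F(\lambda_S)(1),\qquad\lambda\in\Lambda,
\]
defines a $\Gamma$-invariant function on chambers. If $F$ is also $U_{-\alpha,S}$-invariant for some $\alpha\in\Delta$, then $f$ is constant on $\alpha$-panels.
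\end{lemma}

Here an $\alpha$-panel is a translate of the set of chambers $\bP_{\{\alpha\}}(\Q)c_0$.

\begin{proof}
Arithmetic groups are finitely generated and have finitely many orbits on rational flags \cite[Chapter 4]{PlR}. In particular, $\Lambda$ is transitive on chambers for large $S$. Assume also that all primes outside $S$ are good. Then $\Lambda\cap\bP=(\Lambda\cap\bM)(\Lambda\cap\bN)$.

The function $\lambda\mapsto F(\lambda_S)(1)$ is right $\Gamma$-invariant and left $(\Lambda\cap\bN)$-invariant. For $\mu=\mu_Sk\in\Lambda\cap\bM$, we have
\[
F(\mu_S\lambda_S)(1)=F(\lambda_S)(\mu k^{-1})=F(\lambda_S)(1).
\]
So $f$ is well-defined and $\Gamma$-invariant.

By the finiteness statements above, some finitely generated subgroup of $\bP_{\{\alpha\}}(\Q)$ is transitive on the $\alpha$-panel of $c_0$. Write its generators as words in $\bP(\Q)$ and $\bU_{-\alpha}(\Q)$. For large $S$, all letters lie in $\Lambda$. Then $\Lambda\cap\bP$ and $\Lambda\cap\bU_{-\alpha}$ generate $\Lambda\cap\bP_{\{\alpha\}}$, which gives the last claim.
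\end{proof}

A \emph{sign pattern} is a subset $Y\subseteq R\setminus\Psi$ obtained by choosing one of the two rays on each line spanned by a root outside $\Psi$, and taking the roots on the chosen rays. We say that $F\in\cF_S$ \emph{has pattern $Y$} if it is invariant under $U_{\beta,S}$ for all $\beta\in Y$.

\begin{lemma}\label{lem_cancel}
Given $\sigma$, the following holds for all sufficiently large $S$.
\begin{enumerate}
\item If $\beta\notin\Psi$ and $F\in\cF_S$ is invariant under $U_{\beta,S}$ and $U_{-\beta,S}$, then $F=0$.
\item If $\sum_YF_Y=0$, where each $F_Y\in\cF_S$ has pattern $Y$, then all $F_Y$ vanish.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S$ contain, for each $\beta\notin\Psi$, a prime $\ell$ as in Lemma~\ref{lem_psi}(1). In (1), the values of $F$ are fixed by $M\cap H_{\beta,\ell}$, so they vanish.

In (2), the partial sum over the patterns containing $\beta$ is the negative of the partial sum over those containing $-\beta$. By (1), both are zero. Repeating this for each line of roots outside $\Psi$ isolates the individual terms.
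\end{proof}

\subsection{Averaging over flag varieties}
For $J\subseteq\Delta$, let $X_J$ be the compact space of $\Q_S$-points of the flag variety $\bL_J/\bM\bN_J$. Its rational points are dense, and they are the chambers of the building of $\bL_J$. Let $x_0,y_0\in X_J$ be the points fixed by $\bM\bN_J$ and $\bM\bar\bN_J$. The group $H_{J,S}$ is transitive on $X_J$, and the complement of the open cell $N_{J,S}\,y_0$ has measure zero.

For $m\in M_S$, put
\[
\delta(m)=\prod_{p\in S}\bigl|\det(\Ad(m_p)\mid\operatorname{Lie}\bN)\bigr|_p^{-1}.
\]
Conjugation by $H_{J,S}$ preserves the Haar measure of $N^J_S$. Hence a function $\xi$ on $H_{J,S}$ with
\[
\xi(m\bar nh)=\delta(m)\xi(h)\qquad(m\in M\cap H_{J,S},\ \bar n\in\bar N_{J,S})
\]
is the same as a density on $X_J$, via $h\mapsto h^{-1}y_0$. The integral of an integrable density can be computed on any translate of the open cell. This says that
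\begin{equation}\label{eq_density}
\int_{N_{J,S}}\xi(nh)\,dn\quad\text{is independent of }h\in H_{J,S}.
\end{equation}

The set $M_S\bar N_S\bs G_S/K_S$ is finite and $\delta$ is trivial on compact subgroups. So there is a function $\rho\colon G_S/K_S\to\R_{>0}$ with $\rho(m\bar nx)=\delta(m)\rho(x)$ for $m\in M_S$ and $\bar n\in\bar N_S$. By \eqref{eq_density} for $J=\Delta$, and since $G_S=M_SH_{\Delta,S}$, we can scale it so that $\int_{N_S}\rho(nx)\,dn=1$ for all $x\in G_S$. If $F\in\cF_S$ is bounded on each coset $N_Sx$, we set
\[
(\Av F)(x)=\int_{N_S}\rho(nx)F(nx)\,dn .
\]

\begin{lemma}\label{lem_average}
The function $\Av F$ lies in $\cF_S$ and is $N_S$-invariant. It equals $F$ if $F$ is $N_S$-invariant. If $\alpha\in\Delta\cap\Psi$ and $F$ is bounded and $U_{-\alpha,S}$-invariant, then $\Av F$ is $U_{-\alpha,S}$-invariant.
\end{lemma}
\begin{proof}
The integral converges in the Hilbert completion of $\sigma$. The substitution $n\mapsto mnm^{-1}$ gives $(\Av F)(mxk)=\sigma(m)(\Av F)(x)$. So each value is fixed by a compact open subgroup of $M$. The corresponding fixed space of $\sigma$ is finite-dimensional, hence the value lies in $\sigma$. The first two statements follow.

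For the last one, let $h\in H_{\alpha,S}$. Writing $N_S=U_{\alpha,S}N^{\{\alpha\}}_S$ and conjugating the second factor by $h$, we get
\[
(\Av F)(hx)=\int_{N^{\{\alpha\}}_S}\int_{U_{\alpha,S}}(\rho F)(uhnx)\,du\,dn .
\]
As $\alpha\in\Psi$, the function $F$ is invariant under $(M\cap H_{\alpha,S})U_{-\alpha,S}$. So $h\mapsto(\rho F)(hnx)$ is a density. By \eqref{eq_density}, the inner integral does not depend on $h$.
\end{proof}

\section{Invariant cochains on the building}\label{sec_cochains}

\subsection{The top degree}
The following is the dual form of the surjectivity of $\pi_*$.

\begin{proposition}\label{prop_top}
Let $f$ be a $\Gamma$-invariant function on chambers that vanishes on $\St$. Then $f=\sum_{\alpha\in\Delta}f_\alpha$, where $f_\alpha$ is $\Gamma$-invariant and constant on $\alpha$-panels. That is, $f$ is the coboundary of a $\Gamma$-invariant cochain.
\end{proposition}
\begin{proof}
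Put $F(\gamma)=f(\gamma^{-1}c_0)$. This is a bounded $N$-invariant function on $\bM(\Q)\bs G/K$. Since $MN\bs G/K$ is finite, only finitely many $F^\sigma$ are non-zero. Choose $S$ large enough for all of these $\sigma$.

For $w\in W$ with representative $\dot w\in\bG(\Q)$, put $F_w(g)=F(\dot wg)$. This is again a function on $\bM(\Q)\bs G/K$, and it is $U_\beta$-invariant whenever $w\beta>0$. Evaluating $f$ on the cycles $\gamma^{-1}[\Sigma]$ gives $\sum_w\sgn(w)F_w=0$.

Fix $\sigma$. The function $F_w^\sigma$ has pattern $w^{-1}R^+\setminus\Psi$. By Lemma~\ref{lem_cancel}, we have
\[
F^\sigma=-\sum_{\substack{w\neq1\\ w^{-1}R^+\setminus\Psi\,=\,R^+\setminus\Psi}}\sgn(w)\,F_w^\sigma\qquad\text{on }G_S .
\]
For each $w$ in this sum, there is $\alpha\in\Delta$ with $w\alpha<0$. The condition on $w$ forces $\alpha\in\Psi$. Now apply $\Av$. By Lemma~\ref{lem_average}, the left side is unchanged, while the term indexed by $w$ becomes invariant under both $N_S$ and $U_{-\alpha,S}$. Summing over $\sigma$ and using \eqref{eq_components} and Lemma~\ref{lem_dictionary} finishes the proof.
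\end{proof}

\subsection{Lower degrees}

\begin{proposition}\label{prop_lower}
Every $\Gamma$-invariant cocycle of degree less than $r-1$ in the augmented cochain complex of $\cB$ is the coboundary of a $\Gamma$-invariant cochain.
\end{proposition}
\begin{proof}
An invariant cochain of degree $r-1-q$ is a family $(F_I)_{|I|=q}$ of functions $F_I$ on $\bP_I(\Q)\bs G/K$. For suitable orientations, the component of its coboundary at a set $I$ of size $q-1$ is
\[
\sum_{\alpha\notin I}[I:\alpha]\,F_{I\cup\{\alpha\}},\qquad\text{where }[I:\alpha]=(-1)^{|\{\beta\in I\,\mid\,\beta<\alpha\}|}
\]
for a fixed ordering of $\Delta$. Let $(F_I)$ be a cocycle with $q\geq1$.

The functions $g\mapsto F_I^\sigma(g)(1)$ are invariant under $\bM(\Q)$, $N$ and the $U_{-\alpha}$ with $\alpha\in I$. So they form an invariant cocycle as well. Only finitely many $\sigma$ contribute, and we may assume that there is just one. Put $J=\Delta\cap\Psi$. By Lemma~\ref{lem_psi}(1), we have $F_I=0$ unless $I\subseteq J$. In particular, we may assume $|J|\geq q$.

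Let $\Sigma_J$ be the Coxeter complex of $W_J$. For $I\subseteq J$, let $\tau_I$ be the face of the fundamental chamber with stabiliser $W_I$. So $\tau_J$ is the empty simplex, and $\partial\tau_I=\sum_{\alpha\in J\setminus I}[I:\alpha]\tau_{I\cup\{\alpha\}}$. For $I\neq\emptyset$, the subcomplex
\[
D_I=\{v\in\Sigma_J\mid\alpha(v)\leq0\text{ for all }\alpha\in I\}
\]
contains $\tau_I$. It is contractible, being the intersection of a sphere with a closed convex cone that is not a linear subspace. By descending induction on $I$, we can choose chains $z_I$ in $D_I$ with
\[
\partial z_I=\tau_I-\sum_{\alpha\in J\setminus I}[I:\alpha]\,z_{I\cup\{\alpha\}} .
\]
Indeed, the right side is a reduced cycle in $D_I$.

For $g\in G$, the rule $w^{-1}\tau_I\mapsto F_I(\dot wg)$ defines a cocycle $f^g$ on $\Sigma_J$. For $I\subseteq J$ of size $q+1$, put $B_I(g)=f^g(z_I)$. Since $f^g$ vanishes on boundaries,
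\begin{equation}\label{eq_primitive}
F_I=\sum_{\alpha\in J\setminus I}[I:\alpha]\,B_{I\cup\{\alpha\}}\qquad(I\subseteq J,\ |I|=q).
\end{equation}

The function $B_I$ is a linear combination of functions $g\mapsto F_{I'}(\dot wg)$ with $w^{-1}\tau_{I'}\subseteq D_I$. So it is a bounded function on $\bM(\Q)\bs G/K$. Let $\alpha\in I$. Every simplex of $D_I$ is a face of a chamber on the side $\alpha\leq0$. We can therefore choose $w$ in its coset $W_{I'}w$ such that $w\alpha<0$. This shows that $B_I$ is $U_{-\alpha}$-invariant.

Take $\sigma$-components in \eqref{eq_primitive}, restrict to $G_S$ for large $S$, and apply $\Av$. By Lemmas~\ref{lem_average} and~\ref{lem_dictionary}, the function $\Av B_I^\sigma$ defines a $\Gamma$-invariant function on chambers that is constant on $\alpha$-panels for all $\alpha\in I$. This is a function on simplices of type $I$. Together with zero for $I\not\subseteq J$, these functions form an invariant cochain with coboundary $(F_I)$.
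\end{proof}

\section{Functionals that vanish on folded classes}\label{sec_kernel}

The aim of this section is to prove the following.

\begin{proposition}\label{prop_kernel}
Let $\varphi\colon\St\to\C$ be a $\Gamma$-invariant functional that vanishes on all folded classes. Then $\varphi(z)=0$ for every $z\in\St$ whose image in $\tilde H_{r-1}(\Gamma\bs\cB)$ is zero.
\end{proposition}

We fix such a $\varphi$ and put $\Phi(\gamma)=\varphi(\gamma^{-1}[\Sigma])$. This is a function on $\bM(\Q)\bs G/K$ with $\Phi(\dot wg)=\sgn(w)\Phi(g)$. Unlike the functions in Section~\ref{sec_cochains}, it is not known in advance to be bounded.

We also fix $\sigma$. For each root $\beta$, we choose a word $s_\beta$ in $\bU_{\pm\beta}(\Q)$ that represents the reflection in $\beta$. We take $S$ so large that the lemmas of Section~\ref{sec_basics} apply for every base, all primes outside $S$ are good, and the letters of all $s_\beta$ lie in $\Lambda$. When rational unipotent elements or the $s_\beta$ act on functions on $G_S$, they do so through their $S$-components.

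\subsection{Motivation for \texorpdfstring{$\SL_3$}{SL3}}
An apartment is a hexagon, and it has three walls. Suppose that $\Psi=\emptyset$. Cutting $\Phi^\sigma$ along all three walls gives eight pieces, one for each sign pattern. Six of the patterns belong to the chambers of the hexagon. Their pieces are invariant under a maximal unipotent subgroup, so they are functions of a chamber. The other two patterns are $\pm\{e_1-e_2,\,e_2-e_3,\,e_3-e_1\}$. Their root groups generate $\SL_3$, so these two pieces vanish.

In general, we can only cut along the walls of the roots outside $\Psi$. We do this in Step~1. Step~2 shows that each non-zero piece belongs to a Levi subgroup, and Step~3 divides it into chambers.

\subsection{Proof of Proposition~\ref{prop_kernel}, Step 1: Cutting along walls}

\begin{lemma}\label{lem_onewall}
For every $\beta\in R$, we can write $\Phi=\Phi^+_\beta+\Phi^-_\beta$, where $\Phi_\beta^\pm$ is a $U_{\pm\beta}$-invariant function on $\bM(\Q)\bs G/K$.
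\end{lemma}
\begin{proof}
Write $[\Sigma]=\fh^+-\fh^-$ with $\fh^\pm$ supported on the half $\pm\beta\geq0$. Choose representatives $\gamma_0$ for $\bL_\beta(\Q)\bs\bG(\Q)/\Gamma$. For $l\in\bL_\beta(\Q)$, set
\[
\Phi_\beta^+(l\gamma_0\Gamma)=\varphi\bigl(\gamma_0^{-1}(l^{-1}\fh^+-\fh^+)\bigr),\qquad
\Phi_\beta^-(l\gamma_0\Gamma)=\varphi\bigl(\gamma_0^{-1}(\fh^+-l^{-1}\fh^-)\bigr).
\]
The arguments of $\varphi$ are cycles because $l$ fixes the wall. Multiplying $l$ on the right by an element of $\bL_\beta(\Q)\cap\gamma_0\Gamma\gamma_0^{-1}$ changes them by folded classes, up to sign. So both functions are well-defined. Their sum is $\Phi$, and they have the stated invariance because $\bM(\Q)\bU_{\pm\beta}(\Q)$ fixes $\fh^\pm$.
\end{proof}

For $\beta\notin\Psi$, the next lemma recovers the two summands from their sum.

\begin{lemma}\label{lem_operator}
Let $\ell$ be a good prime with $\sigma^{M\cap H_{\beta,\ell}}=0$. For every finite set $S'$ of primes not containing $\ell$, there are linear maps
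\[
\kappa^+_{\beta,\ell},\ \kappa^-_{\beta,\ell}\colon\cF_{S'\cup\{\ell\}}\longrightarrow\cF_{S'}
\]
with the following properties.
\begin{enumerate}
\item Their sum is the restriction map.
\item If $F$ is $U_{\pm\beta,\ell}$-invariant, then $\kappa^\pm_{\beta,\ell}F$ is the restriction of $F$.
\item They preserve invariance under any subgroup of $G_{S'}$.
\item The maps attached to different primes commute.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $K_M=M\cap K_\ell$. Since $\ell$ is good, each $l\in L_{\beta,\ell}$ can be written as $\bar u\,m(l)\,k$ with $\bar u\in U_{-\beta,\ell}$ and $k\in K_\ell$. The coset $m(l)K_M\in M_\ell/K_M$ depends only on $l$. Let $M'$ be generated by $K_M$ and the elements $m(u)$ for $u\in U_{\beta,\ell}$.

We claim that $M'$ contains $M\cap H_{\beta,\ell}$. The map $l\mapsto m(l)M'$ is locally constant. On the dense open set $U_{-\beta,\ell}M_\ell U_{\beta,\ell}$, it sends $\bar umu$ to $mM'$. So it is right $U_{\beta,\ell}$-invariant everywhere. It is also right-invariant under $K_\ell\cap L_{\beta,\ell}$, which contains a representative of the reflection. Hence it is right $H_{\beta,\ell}$-invariant, and the claim follows.

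Recall that $M\cap H_{\beta,\ell}$ is compactly generated. We can therefore choose a compact open subgroup $U_0\subset U_{\beta,\ell}$, normalised by $K_M$, such that $M\cap H_{\beta,\ell}$ already lies in the group generated by $K_M$ and the $m(u)$ with $u\in U_0$. Using the probability Haar measure on $U_0$, define
\[
t\colon\sigma^{K_M}\to\sigma^{K_M},\qquad tv=\int_{U_0}\sigma(m(u))v\,du .
\]
This is an average of finitely many vectors with the same norm as $v$. If $tv=v$, they are all equal to $v$. Then $v$ is fixed by $M\cap H_{\beta,\ell}$, so $v=0$. Thus $1-t$ is injective. The map $t$ commutes with the elements of $M$ that are trivial at $\ell$. So $\sigma^{K_M}$ is a union of finite-dimensional $t$-stable subspaces, and $1-t$ is bijective.

For $x\in G_{S'}$, set
\[
(\kappa^+_{\beta,\ell}F)(x)=(1-t)^{-1}\Bigl(\int_{U_0}F(ux)\,du-tF(x)\Bigr),
\]
and define $\kappa^-_{\beta,\ell}$ by (1). The integral is a finite sum, and it is fixed by $K_M$ because $K_M$ normalises $U_0$. It equals $F(x)$ if $F$ is $U_{\beta,\ell}$-invariant. If $F$ is $U_{-\beta,\ell}$-invariant, then $F(ux)=\sigma(m(u))F(x)$, so the integral equals $tF(x)$. This proves (2). The remaining assertions hold because elements of $G$ at different primes commute.
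\end{proof}

\begin{lemma}\label{lem_patterns}
On $G_S$, we have $\Phi^\sigma=\sum_Y\Phi_Y$, where $\Phi_Y\in\cF_S$ has pattern $Y$. For every $\beta\in R$, each $\Phi_Y$ is the sum of a $U_{\beta,S}$-invariant and a $U_{-\beta,S}$-invariant element of $\cF_S$.
\end{lemma}
\begin{proof}
Choose roots $\beta_1,\dots,\beta_d$, one on each line spanned by a root outside $\Psi$. By Lemma~\ref{lem_psi}(1), there are distinct primes $\ell_1,\dots,\ell_d\notin S$ such that Lemma~\ref{lem_operator} applies to each pair $(\beta_i,\ell_i)$. A pattern $Y$ is given by signs $\epsilon_i$ with $\epsilon_i\beta_i\in Y$. Restrict $\Phi^\sigma$ to $G_{S\cup\{\ell_1,\dots,\ell_d\}}$ and put
\[
\Phi_Y=\kappa^{\epsilon_1}_{\beta_1,\ell_1}\cdots\kappa^{\epsilon_d}_{\beta_d,\ell_d}\Phi^\sigma .
\]
These functions sum to $\Phi^\sigma$ by (1).

Fix $i$. By (4), we may apply the $i$-th operator last. By (3) and Lemma~\ref{lem_onewall}, the other operators produce a function $F^++F^-$, where $F^\pm$ is invariant under $U_{\pm\beta_i,S\cup\{\ell_i\}}$. By (1) and (2), $\Phi_Y$ is the restriction of $F^{\epsilon_i}$. So $\Phi_Y$ has pattern $Y$. The last claim follows from (3) by applying all the operators to $(\Phi_\beta^\pm)^\sigma$.
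\end{proof}

\subsection{Proof of Proposition~\ref{prop_kernel}, Step 2: The non-zero pieces}
In this step and the next, we fix a pattern $Y$ with $\Phi_Y\neq0$. For $p\in S$, the stabiliser of $\Phi_Y$ in $G_p$ is a closed subgroup normalised by $M_p$. Let $\fz_p$ be its Lie algebra, and put
\[
Z=\{\gamma\in R\mid\fg_\gamma\subseteq\fz_p\text{ for all }p\in S\}.
\]
Then $Y\subseteq Z$. By Lemma~\ref{lem_bracket}, the set $Z$ is closed: it contains every root that is a sum of two of its elements. Suppose that $Z$ contains all roots of $\bU$, where $\bU$ is some $\bU_\beta$ or $\bN^J$. Then $\Phi_Y$ is invariant under an open subgroup of $U_S$. Conjugating by $\bT(\Q_S)$ shows that it is invariant under all of $U_S$.

\begin{lemma}\label{lem_base}
There is a base of $R$ for which $Y=R^+\setminus\Psi$.
\end{lemma}
\begin{proof}
Suppose that $\beta\in Y$ and $-\beta\in Z$. As $Z$ is closed and contains the roots on the ray of $\beta$, it contains all roots proportional to $\beta$. Lemma~\ref{lem_cancel}(1) then gives $\Phi_Y=0$, a contradiction. So $Y\subseteq Z\setminus(-Z)$.

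The set $Z\setminus(-Z)$ is closed. Indeed, if $\gamma,\gamma'\in Z$ and $-(\gamma+\gamma')\in Z$, then $-\gamma\in Z$. A closed set of roots that is disjoint from its negative lies in a positive system \cite[Chapter VI, \S1.7, Proposition 22]{Bou}. Hence $Y\subseteq R^+\setminus\Psi$ for some base. Both sets are sign patterns, so they agree.
\end{proof}

From now on, $\Delta$, $\bN$ and $\Av$ refer to this base. Put $J=\Delta\cap\Psi$. By Lemma~\ref{lem_psi}(2), the group $W_J$ preserves $\Psi$, and $R_J\subseteq\Psi$. As $W_J$ also preserves $R^+\setminus R_J$, it preserves $Y$.

\begin{lemma}\label{lem_relations}
Let $\beta\in R_J$ be positive and $s=s_\beta$. Then $s\cdot\Phi_Y=-\Phi_Y$. For $1\neq u\in\bU_\beta(\Q)$, there are $u'\in\bU_\beta(\Q)$ and $\bar u\in\bU_{-\beta}(\Q)$ with
\begin{equation}\label{eq_threeterm}
su\cdot\Phi_Y=u'\cdot\Phi_Y-\Phi_Y,\qquad u\cdot\Phi_Y=\Phi_Y-\bar u\cdot\Phi_Y .
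\end{equation}
The cycle $[x_0,y_0]$ in the building of $\bL_J$ satisfies the same identities.
\end{lemma}
\begin{proof}
Define $\theta\colon\cV\to\cV$ by $(\theta v)(m)=v(s^{-1}ms)$. This operator is unitary. It is the identity on $\sigma$ by Lemma~\ref{lem_psi}(2), so it does not change $\sigma$-components. Since $\Phi(msg)=-\Phi(s^{-1}ms\,g)$, we obtain $\Phi^\sigma(sg)=-\Phi^\sigma(g)$.

Again by Lemma~\ref{lem_psi}(2), the $S$-component of $s$ acts on $\cF_S$, and it permutes the sign patterns by the reflection in $\beta$. This reflection fixes $Y$. Lemma~\ref{lem_cancel}(2) now gives $s\cdot\Phi_Y=-\Phi_Y$.

Write $\Phi_Y=F^++F^-$ with $F^\pm\in\cF_S$ invariant under $U_{\pm\beta,S}$, as in Lemma~\ref{lem_patterns}. The group $M\cap H_{\beta,S}$ acts trivially on $\cF_S$ and contains $s^2$. So $B=\frac12(F^+-s\cdot F^-)$ is invariant under $Q=(M\cap H_{\beta,S})U_{\beta,S}$, and
\[
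\Phi_Y=B-s\cdot B .
\]
The Bruhat decomposition in rank one gives $u'$ and $\bar u$ with $sus\in u'sQ$ and $us\in\bar uQ$. Since $s\cdot B$ is $U_{-\beta,S}$-invariant, we get
\begin{align*}
su\cdot\Phi_Y&=s\cdot B-u's\cdot B=u'\cdot\Phi_Y-\Phi_Y,\\
u\cdot\Phi_Y&=B-\bar u\cdot B=\Phi_Y-\bar u\cdot\Phi_Y .
\end{align*}
The same computation applies to $[x_0,y_0]$, with $B$ replaced by the part of this cycle on the side $\beta\geq0$.
\end{proof}

\begin{lemma}\label{lem_radical}
The function $\Phi_Y$ is $N^J_S$-invariant.
\end{lemma}
\begin{proof}
We show by induction on the height that every $\gamma\in R^+\setminus R_J$ lies in $Z$. If $\gamma$ is simple, then $\gamma\notin\Psi$, so $\gamma\in Y$. Otherwise, $\gamma=\gamma'+\beta$ with positive roots $\gamma'\notin R_J$ and $\beta$. If $\beta\notin R_J$, we are done because $Z$ is closed.

Assume that $\beta\in R_J$, and fix $p\in S$. Let $\fa$ be the $\Q_p$-span of the root spaces of those elements of $R^+\setminus R_J$ that have smaller height than $\gamma$. By induction, $\fa\subseteq\fz_p$. Moreover, $\fa$ is stable under $\Ad(\bU_{-\beta})$. So $\fa$ lies in the Lie algebras of the stabilisers of both $\Phi_Y$ and $\bar u\cdot\Phi_Y$. By \eqref{eq_threeterm}, it also lies in that of $u\cdot\Phi_Y$. This means that $\Ad(u^{-1})\fa\subseteq\fz_p$ for all $u\in\bU_\beta(\Q)$. Hence $\fz_p\supseteq[\fg_\beta,\fg_{\gamma'}]=\fg_\gamma$.
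\end{proof}

\subsection{Proof of Proposition~\ref{prop_kernel}, Step 3: Dividing a piece into chambers}
If $J=\emptyset$, then $\Phi_Y$ is $N_S$-invariant by Lemma~\ref{lem_radical}. Assume that $J\neq\emptyset$, and let $\St_J$ be the Steinberg module of $\bL_J$. The group $E_J$ acts on it through its image in $\bL_J(\Q)$.

\begin{lemma}\label{lem_symbol}
There is an $E_J$-equivariant linear map from $\St_J$ to the $\sigma$-valued functions on $G_S$ that sends $[x_0,y_0]$ to $\Phi_Y$. Moreover, $\Phi_Y$ is invariant under $M\cap H_{J,S}$.
\end{lemma}
\begin{proof}
Consider the span of the pairs $(n[x_0,y_0],\,n\cdot\Phi_Y)$ for $n\in\bN_J(\Q)$. By the Solomon--Tits theorem, it is the graph of a linear map defined on $\St_J$.

Let $\alpha\in J$. Write $n=n'u$ with $n'\in(\bN_J\cap\bN^{\{\alpha\}})(\Q)$ and $u\in\bU_\alpha(\Q)$. Then $s_\alpha n=(s_\alpha n's_\alpha^{-1})\,s_\alpha u$, and the first factor lies in $\bN_J(\Q)$. By Lemma~\ref{lem_relations}, the graph is stable under $s_\alpha$. The elements $s_\alpha$ and $\bN_J(\Q)$ generate $E_J$, so the map is equivariant.

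The group $M\cap E_J$ fixes $[x_0,y_0]$, hence also $\Phi_Y$. The last claim now follows from Lemma~\ref{lem_dense}.
\end{proof}

\begin{lemma}\label{lem_cone}
The function $\Phi_Y$ is bounded on each coset $N_Sx$, and
\[
\Phi_Y=\sum_{w\in W_J}\sgn(w)\,\dot w\cdot\Av\Phi_Y,
\]
where $\dot w$ is a product of elements $s_\alpha$, $\alpha\in J$, that represents $w$.
\end{lemma}
\begin{proof}
Fix $x\in G_S$. The group $H_{J,S}$ is transitive on the pairs of points of $X_J$ that are opposite at every prime of $S$. The stabiliser of $(x_0,y_0)$ is $M\cap H_{J,S}$. By Lemma~\ref{lem_symbol}, the formula
\[
\psi(hx_0,hy_0)=\Phi_Y(h^{-1}x),\qquad h\in H_{J,S},
\]
defines a locally constant function on opposite pairs. We claim that
\begin{equation}\label{eq_cone}
\psi(hx_0,hy_0)=\sum_{w\in W_J}\sgn(w)\,\psi(h\dot wx_0,b)
\end{equation}
whenever $b\in X_J$ is opposite to all $h\dot wx_0$. For $h\in E_J$ and rational $b$, this is the image of \eqref{eq_ST} under the map of Lemma~\ref{lem_symbol}, evaluated at $x$. Such pairs $(h,b)$ are dense, opposition is an open condition, and both sides are locally constant. This proves the claim.

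For each tuple in $X_J^{W_J}$, there is a point $b$ opposite to all of its entries. The function $\psi(-,b)$ is defined and constant near each entry. As $X_J^{W_J}$ is compact, \eqref{eq_cone} shows that $\psi$ is bounded. Together with Lemma~\ref{lem_radical}, this gives the first statement.

Put $\rho_J(g)=\int_{N_S^J}\rho(ug)\,du$. For $h\in H_{J,S}$, Lemma~\ref{lem_radical} gives
\begin{align*}
(\Av\Phi_Y)(h^{-1}x)&=\int_{N_{J,S}}\rho_J(nh^{-1}x)\,\psi(hx_0,hn^{-1}y_0)\,dn\\
&=\int_{N_{J,S}}\rho_J(nx)\,\psi(hx_0,n^{-1}y_0)\,dn .
\end{align*}
The second equality is \eqref{eq_density} for the density $h'\mapsto\rho_J(h'x)\,\psi(hx_0,h'^{-1}y_0)$. This density is defined almost everywhere, and it is integrable because $\psi$ is bounded.

Now take $h=\dot w$ and form the alternating sum over $W_J$. By \eqref{eq_cone}, the integrand becomes $\rho_J(nx)\,\psi(x_0,y_0)$ almost everywhere. Its integral is $\psi(x_0,y_0)=\Phi_Y(x)$.
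\end{proof}

\subsection{Proof of Proposition~\ref{prop_kernel}, Step 4: Conclusion}
Each term $\dot w\cdot\Av\Phi_Y$ in Lemma~\ref{lem_cone} lies in $\cF_S$ and is invariant under $\dot wN_S\dot w^{-1}$. Summing over $Y$, we have shown the following. For every $\sigma$ and all sufficiently large $S$,
\begin{equation}\label{eq_chambers}
\Phi^\sigma=\sum_{c}F_c^\sigma\qquad\text{on }G_S .
\end{equation}
Here $c$ runs over the chambers of $\Sigma$, and $F_c^\sigma\in\cF_S$ is invariant under the group $N_S$ belonging to $c$.

Let $z$ be as in Proposition~\ref{prop_kernel}. Write it as a finite sum $z=\sum_ia_i\gamma_i^{-1}[\Sigma]$ with $\gamma_i\in\bG(\Q)$. Only finitely many $\Phi^\sigma$ are non-zero at one of the points $\dot w\gamma_i$, where $w\in W$. Choose $S$ such that \eqref{eq_chambers} holds for these $\sigma$ and all $\dot w\gamma_i$ lie in $\Lambda$. By \eqref{eq_components} and Lemma~\ref{lem_dictionary}, there are $\Gamma$-invariant functions $f_c$ on the chambers of $\cB$ with
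\[
\Phi(\dot w\gamma_i)=\sum_cf_c(\gamma_i^{-1}w^{-1}c)\qquad\text{for all $w$ and }i .
\]
Let $\epsilon(c)$ be the coefficient of $c$ in $[\Sigma]$, and put $f=|W|^{-1}\sum_c\epsilon(c)f_c$. Then
\[
\varphi(\gamma_i^{-1}[\Sigma])=\frac1{|W|}\sum_{w\in W}\sgn(w)\,\Phi(\dot w\gamma_i)=f(\gamma_i^{-1}[\Sigma]).
\]
So $\varphi(z)=f(z)$. The complex $\Gamma\bs\cB$ has no cells of dimension $r$, so the image of $z$ in it is zero as a chain. Since $f$ is $\Gamma$-invariant, we get $f(z)=0$. \qed

\section{Proofs of the main theorems}\label{sec_proofs}

We return to an arbitrary reductive group $\bG$ and an arbitrary arithmetic subgroup~$\Gamma$.

\begin{proof}[Proof of Theorems~\ref{thm_main} and~\ref{thm_spherical}]
If $r=1$, then $\St$ consists of the $0$-chains with coefficient sum zero. It maps onto $\tilde H_0(\Gamma\bs\cB;\Q)$, and the kernel is spanned by the differences $\gamma c-c$. So both theorems hold. In the setting of Section~\ref{sec_completion}, they follow from Propositions~\ref{prop_top}, \ref{prop_lower} and~\ref{prop_kernel} by linear duality. The statements over $\Q$ and over $\C$ are equivalent.

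In general, the statements depend only on the image of $\Gamma$ in the automorphism group of $\cB$. They also pass from a subgroup $\Gamma'$ of finite index to $\Gamma$. Indeed, the transfer maps from $\Gamma$-coinvariants to $\Gamma'$-coinvariants commute with $\pi_*$ and with the boundary maps. Their composite with the projection back is multiplication by the index. Hence the homology of $\Gamma\bs\cB$ and the kernel and cokernel of $\pi_*$ are quotients of the corresponding spaces for $\Gamma'$. A folded class for $\Gamma'$ is also one for $\Gamma$.

Let $\bG_1,\dots,\bG_k$ be the simply connected covers of the isotropic $\Q$-simple factors of the adjoint group. The building $\cB$ is the join of their buildings. Images of arithmetic groups under surjective homomorphisms of $\Q$-groups are arithmetic \cite[Chapter 4]{PlR}. We may therefore assume that $\Gamma=\Gamma_1\times\dots\times\Gamma_k$, where each $\Gamma_j\subset\bG_j(\Q)$ is covered by the first paragraph.

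Up to a shift, the augmented chain complex of $\Gamma\bs\cB$ is now the tensor product of those of the factors. The K\"unneth formula gives Theorem~\ref{thm_spherical}. It also identifies $\pi_*$ with the tensor product of the maps for the $\Gamma_j$. So $\pi_*$ is surjective, and its kernel is spanned by tensor products of a folded class in one factor with apartment cycles in the others. Such a product is a folded class in $\cB$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_betti}]
The complex $\Gamma\bs\cB$ has $h_I(\Gamma)$ cells of type $I$, and these have dimension $r-1-|I|$. By Theorem~\ref{thm_spherical}, the alternating sum is the dimension of $\tilde H_{r-1}(\Gamma\bs\cB;\Q)$. The inequality follows from Theorem~\ref{thm_main}.

Under the hypothesis on the $\bH_\alpha$, it remains to show that folded classes vanish in $\St_\Gamma$. After conjugating, we may assume that $\fh$ is a half of $\pm[\Sigma]$ bounded by the wall of a simple root $\alpha$. The map
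\[
\Gamma\cap\bL_\alpha\longrightarrow\St_\Gamma,\qquad\gamma\longmapsto\gamma\fh-\fh,
\]
is a homomorphism to a rational vector space. The group $\bL_\alpha$ is an almost direct product of $\bH_\alpha$ and a subgroup $\mathbf{Z}\subseteq\bM$. So $(\Gamma\cap\bH_\alpha)(\Gamma\cap\mathbf{Z})$ has finite index in $\Gamma\cap\bL_\alpha$. The second factor fixes $\fh$.

The first factor is an irreducible lattice in $\bH_\alpha(\R)$, which has no compact factors. If the real rank is at least two, this lattice has finite abelianisation by Margulis' normal subgroup theorem \cite{Mar}. If the real rank is one, the hypothesis leaves only $\mathrm{Sp}(n,1)$ with $n\geq2$ and $\mathrm{F}_4^{-20}$. These have property~(T), see \cite{BHV}, so the abelianisation is again finite. In both cases the homomorphism is zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_quaternion}]
The group $\bG(\R)=\GL_n(\mathbb H)^{[k:\Q]}$ is connected, so $\chi$ is trivial. Each $\bH_\alpha(\R)=\SL_2(\mathbb H)^{[k:\Q]}$ has real rank $[k:\Q]$. So it suffices to evaluate the sum in Corollary~\ref{cor_betti}.

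Parabolic subgroups correspond to flags of direct summands of $\cO^n$. Such a flag splits, so its orbit is determined by the isomorphism classes of its graded pieces. There are $h$ classes of projective $\cO$-modules of rank one. As $k$ has narrow class number one, all projective $\cO$-modules of rank at least two are free, by the theorems of Eichler and Swan \cite[Sections 34 and 35]{Rei}. In particular, every choice of graded pieces occurs. Thus the flags with graded pieces of ranks $n_1,\dots,n_j$ form $h^e$ orbits, where $e$ is the number of indices $i$ with $n_i=1$. They are counted with the sign $(-1)^{n-j}$. The alternating sum is therefore the coefficient of $t^n$ in
\[
\frac{1}{1-(ht-t^2+t^3-\cdots)}=\frac{1+t}{1-(h-1)(t+t^2)},
\]
which is $a_n$.
\end{proof}

\section{Open questions}\label{sec_questions}

Our argument needs characteristic zero for the decomposition of $\cV$, for the averaging operator and for inverting $1-t$. Folded classes make sense over $\Z$, however. One can ask which primes divide the orders of the two finite groups that measure the failure of Theorem~\ref{thm_main} with integral coefficients.

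When some $\bH_\alpha(\R)$ is locally $\mathrm{SO}(n,1)$ or $\mathrm{SU}(n,1)$, Theorem~\ref{thm_main} gives generators for the kernel of $\pi_*$, but not its dimension. It would be interesting to know the relations among folded classes. Do they all come from Levi subgroups of bounded rank?

Finally, we have only considered $H_0(\Gamma;\St)$. Is there a similar description of $H_i(\Gamma;\St)\cong H^{\nu-i}(\Gamma;\Q^\chi)$ in terms of the quotient of the building and the homology of Levi subgroups whose rank is bounded in terms of $i$?

\end{document}
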